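\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tn}[1]{\|#1\|_1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Global rigidity of negatively curved Einstein manifolds,\\ closed or with convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

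\begin{abstract}
A compact hyperbolic $3$-manifold with smooth strictly convex boundary is determined by its topology and by the induced metric on its boundary. In dimension three, hyperbolic metrics are the negative Einstein metrics. We prove that the same rigidity holds, in every dimension $n\geq3$, for compact convex domains of complete Einstein manifolds of negative sectional curvature. The boundary may be empty: two closed Einstein manifolds of negative curvature with isomorphic fundamental groups are homothetic. This extends theorems of Pogorelov, Schlenker and Mostow.
\end{abstract}

\tableofcontents

\section{Definitions and statements}

\paragraph{Einstein manifolds and convex domains.}

Manifolds are connected and of dimension $n\geq 3$. An \emph{Einstein metric} will always be normalised by $\Ric_h=-(n-1)h$. It is \emph{nonpositively curved} if its sectional curvature is $\leq0$, and \emph{negatively curved} if its sectional curvature is bounded above by a negative constant. For $n=3$ these are all just hyperbolic metrics.

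Let $(N,h)$ be a complete nonpositively curved Einstein manifold. A \emph{convex domain} of $N$ is a compact $n$-dimensional submanifold $M$ whose preimage in the universal cover of $N$ is convex, and whose boundary is smooth with positive definite second fundamental form $\II$. The normal exponential map then identifies $N\setminus M$ with $\partial M\times(0,\infty)$. If $N$ is closed, $N$ itself is a convex domain. The mean curvature of the boundary is $H=\tr\II$.

Alexandrov and Pogorelov showed that a convex body of $\mathbb{H}^3$ is determined by the induced metric on its boundary \cite{Ale,Pog}. Fillastre \cite{Fil} proved this for Fuchsian manifolds with convex polyhedral boundary, and stated the corresponding conjecture for all compact hyperbolic $3$-manifolds. For smooth strictly convex boundaries, existence is due to Labourie \cite{Lab} and uniqueness to Schlenker \cite{Sch06}. Prosanov \cite{Pro} treated generic polyhedral metrics, and Dular and Schlenker \cite{DS} treated convex cores. The uniqueness proofs deform the boundary data, and they are tied to dimension three.

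Our main result holds in all dimensions.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be convex domains of two complete negatively curved Einstein manifolds of dimension $n\geq3$.
\begin{itemize}
\item[i)] If the boundaries are empty, every homotopy equivalence $M_1\to M_2$ is homotopic to an isometry.
\item[ii)] Otherwise, every diffeomorphism $M_1\to M_2$ which preserves the induced metrics on the boundaries is homotopic, relative to the boundary, to an isometry.
\end{itemize}
\end{theorem}

The two metrics are not assumed to be locally symmetric, strongly pinched, or close to each other. There is no space of Einstein metrics in which to deform one into the other, so the proof is variational. We show that each metric minimises a volume functional in a class which contains the other one, and we then study the case of equality. The hardest part is the volume inequality, which occupies Section \ref{secvol}.

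\paragraph{Examples.}

Besides the locally symmetric spaces of rank one, closed negatively curved Einstein manifolds were constructed by Fine and Premoselli \cite{FP} for $n=4$, and by Hamenst\"adt and J\"ackel \cite{HJ} for all $n\geq4$. The deformations of $\mathbb{H}^n$ found by Graham and Lee \cite{GrL} form an infinite-dimensional family of complete examples for $n\geq4$. Their geodesic balls are convex domains. By Theorem \ref{main}, the intrinsic metric of a geodesic sphere determines the ball it bounds.

\paragraph{Mostow rigidity for Einstein metrics.}

Closed negatively curved manifolds are aspherical, so part i) gives

\begin{corollary}
A closed negatively curved Einstein manifold is determined up to isometry by its fundamental group. In particular, a closed manifold carries at most one negatively curved Einstein metric, up to isometry.
\end{corollary}

When both metrics are locally symmetric this is Mostow's theorem \cite{Mos}. Koiso \cite{Koi} proved that negatively curved Einstein metrics cannot be deformed. In dimension four, real and complex hyperbolic metrics are known to be unique among all Einstein metrics \cite{BCG,LeB}.

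\paragraph{A volume inequality.}

Let $(N,h)$ be a complete nonpositively curved Einstein manifold. We compare it with a Riemannian $n$-manifold $(X,g)$ through a map $f:X\to N$, in two situations.
\begin{itemize}
\item The \emph{closed case}: $X$ and $N$ are closed and $f$ is a smooth homotopy equivalence. We set $X_0=X$ and $N_0=N$.
\item The \emph{open case}: $X=N$ is not compact, $f$ is the identity, and $g=h$ outside a compact set $X_0=N_0$.
\end{itemize}
We define
\[
s_g=\frac{\max(-\Scal_g,0)}{n(n-1)},\qquad \mathcal V(g)=\int_{X_0}s_g^{n/2}\,dv_g-\vol_h(N_0).
\]

\begin{theorem}\label{volume}
In both cases $\mathcal V(g)\geq0$.

Suppose moreover that $h$ is negatively curved, or locally symmetric without local factor $\mathbb{H}^2$. If $\Scal_g=-n(n-1)$ and $\mathcal V(g)=0$, then $f$ is homotopic to an isometry.
\end{theorem}

For a closed hyperbolic manifold, the inequality is the one conjectured by Schoen \cite{Sco}, which for $n=3$ follows from Perelman's work, see \cite{AST}. It was proved under a lower bound on the Ricci curvature by Besson, Courtois and Gallot \cite{BCG}, and a bound with a non-sharp constant is given in \cite{OAI}. For the open case in dimension three see \cite{BC,DKM,Ren}. For Theorem \ref{main} it is essential that $h$ can be an arbitrary negatively curved Einstein metric, so that the inequality can be used in both directions. Theorem \ref{volume} also covers locally symmetric spaces of higher rank.

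\paragraph{The dual volume.}

For a metric $g$ on a compact manifold $M$ with boundary, let
\[
V^*(g)=\int_M s_g^{n/2}\,dv_g-\frac1{n-1}\int_{\partial M}H_g .
\]
For a hyperbolic $3$-manifold this is the usual dual volume, see e.g. \cite{DS}. The convex realisation of a boundary metric has the following variational description.

\begin{theorem}\label{dual}
Let $M$ be a convex domain with non-empty boundary of a complete nonpositively curved Einstein manifold $(N,h)$. Let $g$ be any metric on $M$ which induces the same metric as $h$ on $\partial M$, and such that $H_g>0$. Then $V^*(g)\geq V^*(h)$.
\end{theorem}

A comparison of this kind for hyperbolic domains is conjectured in \cite{Ren}, where it is proved for $n=3$ and related to the renormalised volume.

\paragraph{Towards a general result.}

We only prove uniqueness: we do not describe the metrics which occur on the boundary when $n\geq4$. The boundary has to be smooth and strictly convex, so polyhedral boundaries and conical singularities are not covered. Finally, the proof uses the complete Einstein manifold around the domain. Such an extension always exists for $n=3$. We do not know if it can be dispensed with for $n\geq4$.

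\section{The volume inequality}\label{secvol}

In this section $f:(X,g)\to(N,h)$ is as in Theorem \ref{volume}. We denote by $\tX$ and $Y$ the universal covers of $X$ and $N$, and we keep the notation $f$ for a lift. This lift is proper, Lipschitz and of degree $\pm1$. The manifold $\tX$ is contractible and has bounded geometry.

\paragraph{Remarks about the method.}

We minimise the integral of the trace norm of the differential among maps homotopic to $f$, with a small potential added. The Euler--Lagrange equation cancels the leading terms in the Weitzenb\"ock formula of a Dirac operator attached to each point of $Y$. The remaining terms bound the Jacobian of the minimiser by the scalar curvature.

For maps defined on surfaces, this energy was studied by Trapani and Valli \cite{TV} and by Bonsante, Mondello and Schlenker \cite{BMS}. Dirac operators with a potential and their localisation go back to Callias \cite{Cal} and Witten \cite{Wit}. The use of spinors on the universal cover of a nonpositively curved manifold is due to Gromov and Lawson \cite{GL}.

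\subsection{Background about nonpositive curvature}

The sectional curvatures of $Y$ lie in $[-(n-1),0]$ and its injectivity radius is infinite. By elliptic regularity for the Einstein equation, all the derivatives of its curvature tensor $R$ are bounded. Our sign convention is that $\ip{R(u,u')u'}{u}$ is the sectional curvature when $u,u'$ are orthonormal.

For $p,p'\in Y$ at distance $r$, let $z(p,p')=-\exp_p^{-1}p'$, the gradient in $p$ of $r^2/2$. We write its covariant derivative as
\begin{equation}\label{dz}
\nabla z=U(p,p')\,dp-A(p,p')\,dp' .
\end{equation}
Here $U$ is the Hessian of $r^2/2$, and $A(p,p')=A(p',p)^*$ is the differential of $\exp_p^{-1}$ at $p'$. By the Rauch theorem $U\geq1$, and $A$ is a \emph{contraction}, i.e. its operator norm is at most $1$. Also $|U|\leq C(1+r)$. If $P$ is the parallel transport from $p'$ to $p$ and $R_z=R(\cdot,z)z$, the Jacobi equation gives, for small $r$,
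\begin{equation}\label{taylor}
U=1-\tfrac13R_z+O(r^3),\qquad A=(1+\tfrac16R_z)P+O(r^3).
\end{equation}
We also have
\begin{equation}\label{trU}
\tr U\geq n+\tfrac12G(r),\qquad\text{where } G(r)=\min(r^2,r).
\end{equation}
Indeed, by the Riccati equation and $U\geq1$, the function $u=(\tr U-n)/r$ satisfies $u'+2u/r+u^2\geq n-1$ along geodesics from $p'$, and $\frac12\min(r,1)$ is a strict subsolution.

Let $F$ be a linear map between Euclidean $n$-spaces and $B=(FF^*)^{1/2}$. The \emph{trace norm} $\tn F=\tr B$ is the maximum of $\ip SF$ over the contractions $S$. A contraction which attains the maximum is said to \emph{calibrate} $F$. In that case $FS^*=B$, and if $F$ is invertible, $S$ is the orthogonal factor of its polar decomposition. Splitting $F$ into its rank-one singular components gives, for any linear map $T$,
\begin{equation}\label{tracenorm}
\tn{TF}\leq\tfrac12\tr\big((1+T^*T)B\big).
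\end{equation}

Let $B\geq0$ be a symmetric endomorphism of $T_pY$ with eigenvalues $\lambda_i$. Let $K_{ij}$ be the sectional curvatures of the coordinate planes of an orthonormal eigenbasis $(e_i)$. We set
\[
\kappa(B)=-\sum_{i,j}\ip{R(Be_i,Be_j)e_j}{e_i}=\sum_{i\neq j}|K_{ij}|\lambda_i\lambda_j .
\]

\begin{lemma}\label{amgm}
We have $\kappa(B)\geq n(n-1)(\det B)^{2/n}$. Suppose that $h$ is as in the second part of Theorem \ref{volume}. If $\det B\to1$ and $\kappa(B)\to n(n-1)$ along a sequence, then $|B-1|\to0$.
\end{lemma}

\begin{proof}
The Einstein condition says that $\sum_{j\neq i}|K_{ij}|=n-1$ for each $i$. So the first claim is the weighted inequality of arithmetic and geometric means.

When $\det B=1$, equality means that $\lambda_i\lambda_j=1$ along each edge of the graph $\{K_{ij}\neq0\}$. This forces $B=1$ unless the graph has a bipartite connected component. In negative curvature the graph is complete, with $n\geq3$ vertices. In a symmetric space, $K_{ij}=0$ means $[e_i,e_j]=0$, so each component spans a factor of $Y$. If the component is bipartite, the rank of this factor is at least half its dimension, so it is a product of hyperbolic planes. This is excluded.

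In both cases the weights $(|K_{ij}|)$ stay in a compact set of weights for which equality forces $B=1$. As $\kappa$ is a convex function of $(\log\lambda_i)$, the second claim follows.
\end{proof}

\subsection{Calibrated maps}

We fix $\eta\in(0,1]$. Constants written $C$ or $c$ are positive and independent of $\eta$. Those written $C_\eta$ may depend on it.

\paragraph{The potential.}

Let $L\geq1$ be a Lipschitz constant of $f$. Choose a smooth nondecreasing function $Q$ on $(-\infty,1)$, equal to $1$ on $(-\infty,0]$ and to $(1-r)^{-4}$ near $1$. There is $c_0\geq1$ with $n(Q-1)+Q'\leq c_0Q^2$. We put
\[
D=1+4c_0L/\eta,\qquad q(r)=Q(r-D+1),\qquad V(0)=0,\qquad V'(r)=\eta\,r\,q(r)\quad(0\leq r<D).
\]
Thus $V(r)=\eta r^2/2$ on $[0,1/\eta]$, $V$ tends to infinity at $D$, and
\begin{equation}\label{barrier}
L\eta\big(n(q-1)+rq'\big)\leq\tfrac14(\eta rq)^2 .
\end{equation}
The same inequality holds for $q_m=\min(q,m)$, $m\geq1$.

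An \emph{admissible map} is a map $\phi=\exp_f w:\tX\to Y$, where $w$ is a $W^{1,2}_\loc$ section of $f^*TN$ over $X$ and $d:=|w|<D$ almost everywhere. It is equivariant, and we also view it as a map from $X$ to $N$. We write
\[
F=d\phi,\qquad v=\eta q(d)\,z(\phi,f),\qquad v_m=\eta q_m(d)\,z(\phi,f).
\]
So $v$ is the gradient of $V(d)$ with respect to $\phi$.

For $\delta\geq0$ consider the convex function
\[
W_\delta(F)=\tr(\delta^2+FF^*)^{1/2}+\tfrac\delta2|F|^2 .
\]
It does not increase when $F$ is composed with a contraction. We always assume $\delta\leq c/D$ with $c$ small.

\begin{definition}
Let $\phi$ be admissible. If $\delta>0$, let $S=(\delta^2+FF^*)^{-1/2}F+\delta F$ be the gradient of $W_\delta$ at $F$. If $\delta=0$, let $S$ be an equivariant measurable field which calibrates $F$. The pair $(\phi,S)$ is a \emph{$\delta$-solution} if $v\in L^1_\loc$ and
\begin{equation}\label{EL}
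\ell(\xi):=\int\ip S{\nabla\xi}+\ip v\xi=0
\end{equation}
for every bounded, compactly supported $W^{1,2}$ vector field $\xi$ along $\phi$.
\end{definition}

Summing over the deck group shows that (\ref{EL}) on $X$ is equivalent to (\ref{EL}) on $\tX$. In all cases $S$ is a subgradient of $W_\delta$ at $F$, the endomorphism $FS^*$ is symmetric and nonnegative, and $\ip SF\geq\tn F-n\delta+\delta|F|^2$.

By (\ref{dz}), $\nabla v_m=\eta q_m(UF-A\,df)+\eta q_m'\,z\otimes\nabla d$. For $\delta=0$ this gives
\[
\ip S{\nabla v_m}\geq\eta q_m(\tn F-\tn{df})-L\eta\,d\,q_m' ,
\]
because the part of $\nabla d$ which involves $F$ contributes a nonnegative multiple of $\ip{FS^*z}z$. For $\delta>0$ the term $\delta F$ of $S$ contributes at least $-C\delta\eta(q_m+d\,q_m')$, as one sees by completing squares. With (\ref{barrier}) we obtain
\begin{equation}\label{dv}
\ip S{\nabla v_m}\geq\eta(\tn F-\tn{df})-\tfrac14|v_m|^2-C\delta(1+|v_m|^2).
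\end{equation}

\paragraph{Estimates for solutions.}

\begin{lemma}\label{local}
For any $\delta$-solution and any $x\in\tX$,
\[
\int_{B(x,1)}W_\delta(F)+\eta^{-1}\big(|v|+|v|^2\big)\leq C\Big(1+\int_{B(x,2)}d\Big).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be a cutoff function, and use (\ref{EL}) with $\xi=\omega^2z$, where $z=z(\phi,f)$. We have $\ip S{\nabla z}\geq\tn F+\frac\delta2|F|^2-C$ and $\ip vz=|v|d$. As $\delta d\leq1$, the term containing $\nabla\omega$ is bounded by $\frac\delta4\omega^2|F|^2+Cd$. This bounds the integral of $W_\delta(F)+|v|d$ on $B(x,3/2)$.

Next, $|v|\leq\eta(d+|v|d)$, because $q=1$ on $[0,1/\eta]$. Finally (\ref{dv}) gives, on the support of a smaller cutoff function $\omega$,
\begin{equation}\label{testv}
\ip S{\nabla(\omega^2v_m)}+\ip v{\omega^2v_m}\geq\tfrac14\omega^2|v_m|^2-C\big(\eta+|v|+\delta^2|F|^2\big).
\end{equation}
We integrate this and let $m\to\infty$.
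\end{proof}

Let $T_\tau$ be the flow of a smooth vector field on $X$ with compact support $K$, and lift it to $\tX$. Put $\phi_\tau=\phi\circ T_\tau$, $F_\tau=d\phi_\tau$ and $\xi_\tau=\exp_\phi^{-1}\phi_\tau$. With $U$ and $A$ evaluated at $(\phi,\phi_\tau)$, let
\begin{equation}\label{gain}
e_\tau=\big[W_\delta(F_\tau)-W_\delta(F)-\ip S{AF_\tau-F}\big]+\tr\big((U-1)FS^*\big).
\end{equation}
Both terms are nonnegative, the first one because $W_\delta(F_\tau)\geq W_\delta(AF_\tau)$.

\begin{lemma}\label{translation}
For any $\delta$-solution and $|\tau|\leq1$,
\[
\int_Xe_\tau+\frac\eta4|\xi_\tau|^2\leq C\tau^2\int_K\big(1+W_\delta(F)+\eta^{-1}|v|^2\big),
\]
where $C$ depends on the vector field.
\end{lemma}

\begin{proof}
As $\nabla\xi_\tau=AF_\tau-UF$, Equation (\ref{EL}) gives
\begin{equation}\label{twosided}
\int(e_\tau+e_{-\tau})-\int\ip v{\xi_\tau+\xi_{-\tau}}=\int\big(W_\delta(F_\tau)+W_\delta(F_{-\tau})-2W_\delta(F)\big).
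\end{equation}
The integral of $W_\delta(F_\tau)$ is the energy of $\phi$ for the metric $T_{-\tau}^*g$. For a fixed map, $W_\delta$ is a concave function of the inverse metric $g^{-1}$, with a supergradient bounded by $CW_\delta$. We bound $W_\delta$ above by the corresponding affine function. The terms of first order for $\tau$ and $-\tau$ cancel, so the right side of (\ref{twosided}) is at most $C\tau^2\int_KW_\delta(F)$.

Let $\gamma$ and $\beta$ be the geodesics, parameterised by $[0,1]$, from $\phi(x)$ to $\phi(T_\tau x)$ and from $f(x)$ to $f(T_\tau x)$. A change of variables gives
\[
-\int\ip v{\xi_\tau+\xi_{-\tau}}=\int_K(1+O(\tau))\ip{v(T_\tau x)}{\gamma'(1)}-\ip{v(x)}{\gamma'(0)} .
\]
The function $\mathbf V=V\circ\dist$ is convex on $Y\times Y$, and its Hessian is bounded by $C(1+V'^2)$. Along the geodesic $(\gamma,\beta)$, the distance is largest at an endpoint. The derivative of $d\mathbf V(\gamma',0)$ along this geodesic is
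\begin{align*}
\Hess\mathbf V\big((\gamma',\beta'),(\gamma',0)\big)&\geq\tfrac12\Hess\mathbf V\big((\gamma',0),(\gamma',0)\big)-\tfrac12\Hess\mathbf V\big((0,\beta'),(0,\beta')\big)\\
&\geq\tfrac\eta2|\xi_\tau|^2-C\tau^2\big(1+|v(x)|^2+|v(T_\tau x)|^2\big).
\end{align*}
The error due to the factor $O(\tau)$ is at most $\frac\eta4|\xi_\tau|^2+C\tau^2\eta^{-1}|v(T_\tau x)|^2$. The lemma follows.
\end{proof}

\paragraph{Existence.}

\begin{proposition}\label{existence}
For each $\eta$ there is a $0$-solution such that $\int_XG(d)\leq C$.
\end{proposition}

\begin{proof}
\emph{Minimisation.} Let $\delta>0$. In the closed case we minimise the integral of
\[
\Lambda=W_\delta(F)-W_\delta(df)+V(d)
\]
among admissible maps. In the open case we add to $\Lambda$ the divergence term
\[
-c_\delta\,\frac{dv_h}{dv_g}\,\Div_h(\theta w),\qquad c_\delta=\delta+(1+\delta^2)^{-1/2}\in[1,2].
\]
Here $\theta:N\to(0,1]$ is smooth, equal to $1$ outside a compact set, and satisfies $|\nabla\theta|_h\leq\theta/4$. On $X_0$ it is so small that $2\theta\|F\|_{1,h}\,dv_h\leq\|F\|_{1,g}\,dv_g$ for all $F$. As $w(x)=-z(x,\phi(x))$, Equations (\ref{dz}) and (\ref{trU}) give
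\begin{equation}\label{divw}
\Div_hw\leq\|F\|_{1,h}-n-\tfrac12G(d).
\end{equation}
Outside $X_0$, convexity gives $W_\delta(F)\geq W_\delta(df)+c_\delta(\tn F-n)$. Since $d\leq G(d)+1$, we obtain $\Lambda\geq cG(d)+V(d)-C\mathbf 1_K$, for a compact set $K$ independent of $\delta$ and $\eta$.

In both cases $\Lambda$ is convex in $F$, locally coercive in $W^{1,2}$, bounded below by an integrable function, and zero for $\phi=f$. So a minimiser exists. It satisfies $\int V(d)\leq C$, together with $\int\tn F\leq C$ in the closed case and $\int G(d)\leq C$ in the open case.

\emph{The minimiser is a $\delta$-solution.} We make affine variations of $w$ with compact support. They show that $\ell(\xi)\geq0$ as soon as $\ip\xi z\leq-c|\xi|$ wherever $d$ is close to $D$, with $z=z(\phi,f)$. Indeed such a variation decreases $V(d)$ there, and the difference quotients of $V(|w|)$ converge monotonically.

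For a cutoff function $\omega$ we thus get $v\in L^1_\loc$ and $\ell(\omega^2z)\leq0$. The field $v_m-\eta mz$ vanishes when $d$ is close to $D$, so $\eta m\,\ell(\omega^2z)=\ell(\omega^2v_m)$. By the pointwise inequality (\ref{testv}), this is bounded below independently of $m$. Hence $\ell(\omega^2z)=0$. For any $\xi$, choose $\omega=1$ on its support. Then $\ell(\pm\xi-k\omega^2z)\geq0$ for large $k$, so $\ell(\xi)=0$.

\emph{The limit $\delta\to0$.} By Lemmas \ref{local} and \ref{translation}, the minimisers $\phi_\delta$ are bounded in $W^{1,2}_\loc$ and the fields $v_\delta$ in $L^2_\loc$. Along a sequence, $\phi_\delta$ converges weakly and almost everywhere to a map $\phi$. It is admissible by the Fatou lemma, and $v_\delta\to v$ weakly. As $\delta F_\delta\to0$ in $L^2_\loc$, we may assume that $S_\delta$ converges weakly to a field of contractions $S$. The products $F_\delta S_\delta^*$ are locally equi-integrable.

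Let $(E_\alpha)$ be an orthonormal frame on $Y$ and $u$ a smooth function on $Y$. Use (\ref{EL}) with $\xi=\omega\,(u\circ\phi_\delta-u\circ\phi)E_\alpha$. The terms in which $u\circ\phi_\delta-u\circ\phi$ is not differentiated tend to $0$, hence so does the remaining one. This says that $F_\delta S_\delta^*\to FS^*$ weakly in $L^1_\loc$. Taking traces and using lower semicontinuity, we get $\ip SF\geq\tn F$, so $S$ calibrates $F$. In the frame $(E_\alpha)$, the connection terms of (\ref{EL}) are linear in $FS^*$. So (\ref{EL}) passes to the limit, as do the integral bounds above.

\emph{The bound on $d$ in the closed case.} Let $\Omega\subset\tX$ be a smooth bounded connected domain which contains a fundamental domain and its translates by a finite generating set of $\pi_1X$. By the Poincar\'e inequality there is $y\in Y$ with $\int_\Omega\dist(\phi,y)\leq C$. By equivariance, each generator moves $y$ by at most $C$.

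The set of such points $y$ is bounded. Otherwise $\pi_1N$ would fix a point at infinity, and the gradient of a Busemann function would descend to the closed manifold $N$, with divergence at least $1/2$ by (\ref{trU}). Hence $\int_Xd\leq C$.
\end{proof}

From now on $(\phi,S)$ is this solution, $B=FS^*=(FF^*)^{1/2}$, and $J=\det B$.

\subsection{A bound on the Jacobian}

\paragraph{Dirac operators with a potential.}

Let $\rho$ be the distance to a base point of $\tX$. We say that a function $\chi$ is \emph{rapidly decreasing} if, for all finite $k$ and $p$, the function $x\mapsto(1+\rho(x))^k\|\chi\|_{W^{1,p}(B(x,1))}$ is square integrable.

\begin{lemma}\label{spinor}
Let $\Phi_0:\tX\to\R^n$ be smooth, Lipschitz, proper and of non-zero degree. Let $\Phi\in W^{1,2}_\loc$ be such that $\Phi-\Phi_0$ is bounded and the integrals of $|d\Phi|$ on unit balls are bounded. Then there is a rapidly decreasing function $\chi\geq0$ with $\int\chi^2=1$ and
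\[
\int_{\tX}|\nabla\chi|^2+\Big(|\Phi|^2-\tn{d\Phi}+\tfrac14\Scal_g\Big)\chi^2\leq0 .
\]
\end{lemma}

\begin{proof}
As $\tX$ is contractible, $T\tX\oplus\R^n$ has a graded complex spinor bundle. Let $\mathsf c$ be its Clifford multiplication, and consider the odd symmetric operator
\[
\mathcal D_\Phi=\sum_j\mathsf c(e_j)\nabla_{e_j}+i\,\mathsf c(\Phi),
\]
where $(e_j)$ is an orthonormal frame of $\tX$. The Lichnerowicz formula reads
\begin{equation}\label{lich}
\mathcal D_\Phi^2=\nabla^*\nabla+\tfrac14\Scal_g+|\Phi|^2+i\sum_j\mathsf c(e_j)\mathsf c(d\Phi(e_j)).
\end{equation}
In a singular basis of $d\Phi$, one sees that the last term has norm at most $\tn{d\Phi}$.

Since $\tX$ is complete and $|\Phi_0|\to\infty$, the operator $\mathcal D_{\Phi_0}$ is essentially self-adjoint with compact resolvent. Its graded index is $\pm\deg\Phi_0$. Indeed, we may make the zeros of $\Phi_0$ non-degenerate and multiply $\Phi_0$ by a large constant without changing the index. By (\ref{lich}) the small eigenvalues then localise at the zeros. Each zero contributes the ground state of a harmonic oscillator, whose parity is given by the sign of $\det d\Phi_0$. This is Witten's proof of the Poincar\'e--Hopf formula \cite{Wit}, \cite[Ch. 4]{Zha}. It applies unchanged, because $\Scal_g$ and $d\Phi_0$ are bounded and $|\Phi_0|$ is bounded below away from the zeros.

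The operator $\mathcal D_\Phi$ is a bounded odd perturbation of $\mathcal D_{\Phi_0}$. So it has the same index, and its kernel contains a spinor $\psi$ of $L^2$ norm $1$. The spinors $\psi_k=e^{\min(\rho,k)}\psi$ satisfy $\|\mathcal D_{\Phi_0}\psi_k\|\leq C'\|\psi_k\|$, with $C'$ independent of $k$. By (\ref{lich}), $\int|\Phi_0|^2|\psi_k|^2\leq C''\int|\psi_k|^2$. As $\Phi_0$ is proper, it follows that $e^\rho\psi\in L^2$. The potential grows at most linearly, so local elliptic estimates show that $\psi$ is rapidly decreasing.

We can therefore integrate (\ref{lich}) against $\psi$. The Kato inequality gives the result with $\chi=|\psi|$.
\end{proof}

Fix $y\in Y$. In the rest of this subsection $z$, $U$ and $A$ are evaluated at $(\phi(x),y)$, and we set
\begin{equation}\label{Gamma}
\Gamma=U-\tfrac12(1+AA^*)\geq0 .\qquad\text{By (\ref{taylor}),}\quad\Gamma=-\tfrac12R_z+O(|z|^3).
\end{equation}

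\begin{proposition}\label{key}
For each $t\geq1$ there is $\chi\in W^{1,2}(\tX)$ with $\int\chi^2=1$ and
\begin{gather}
\int\Big(t\tr(\Gamma B)+\frac\eta2\big(\tn F-\tn{df}\big)+\frac14\Scal_g\Big)\chi^2\leq0,\label{k1}\\
\int|\nabla\chi+t\chi S^*z|^2\leq C_\eta,\label{k2}\\
\int|\nabla\chi|^2+t^2|z|^2\chi^2\leq C_\eta\,t .\label{k3}
\end{gather}
\end{proposition}

\begin{proof}
Apply Lemma \ref{spinor} to $\Phi=t\exp_y^{-1}\circ\,\phi$ and $\Phi_0=t\exp_y^{-1}\circ f$. Here $|\Phi|=t|z|$ and $d\Phi=tA^*F$. By (\ref{tracenorm}),
\begin{equation}\label{k4}
\int|\nabla\chi|^2+\Big(t^2|z|^2-\frac t2\tr\big((1+AA^*)B\big)+\frac14\Scal_g\Big)\chi^2\leq0 .
\end{equation}
Let $Z=tz+\frac12v_m$. By Lemma \ref{local} and the decay of $\chi$, Equation (\ref{EL}) holds on $\tX$ for $\xi=\chi^2Z$. As $|S^*Z|\leq|Z|$, it gives
\[
\int|\nabla\chi+\chi S^*Z|^2\leq\int|\nabla\chi|^2+\big(|Z|^2-\ip vZ-\ip S{\nabla Z}\big)\chi^2 .
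\]
By (\ref{dv}),
\[
\ip S{\nabla Z}\geq t\tr(UB)+\frac\eta2\big(\tn F-\tn{df}\big)-\frac18|v|^2 .
\]
When $m\to\infty$, the function $|Z|^2-\ip vZ$ tends to $t^2|z|^2-\frac14|v|^2$, and dominated convergence applies. Adding (\ref{k4}), we find
\[
\int\big|\nabla\chi+\chi S^*(tz+\tfrac12v)\big|^2+\Big(t\tr(\Gamma B)+\frac\eta2\big(\tn F-\tn{df}\big)+\frac18|v|^2+\frac14\Scal_g\Big)\chi^2\leq0 .
\]
This contains (\ref{k1}). As $\Scal_g$ and $df$ are bounded, it also gives (\ref{k2}) and $\int\tn F\chi^2\leq C_\eta$. Then (\ref{k3}) follows from (\ref{k4}).
\end{proof}

\paragraph{Localisation.}

Define
\[
\Psi=\Scal_g+\kappa(B)+2\eta\big(\tn F-\tn{df}\big),\qquad E=\{x\in X:\ J>0,\ \Psi\leq0\}.
\]

\begin{proposition}\label{cover}
As measures on $N$, we have $\phi_*(\mathbf 1_EJ\,dv_g)\geq dv_h$.
\end{proposition}

\begin{proof}
A $W^{1,2}$ map is differentiable in the $L^2$ sense almost everywhere. It also agrees, together with its differential, with a $C^1$ map outside a set of arbitrarily small measure \cite[Ch. 6]{EG}. So we can exhaust $\{J>0\}\subset\tX$, up to a null set, by compact sets $K_1\subset K_2\subset\cdots$ such that:
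\begin{itemize}
\item on $K_j$, the maps $\phi$ and $F$ agree with a $C^1$ map and its differential;
\item each point of $K_j$ is a point of $L^2$ differentiability of $\phi$, and a Lebesgue point of $S$ and $B$.
\end{itemize}

Let $\nu_j$ be the image by $\phi$ of the volume measure of $\tX\setminus K_j$. It is a Radon measure, because $\phi$ is at bounded distance from $f$. By the area formula, the set $\{J=0\}$ contributes only to its singular part. So the densities $\vartheta_j$ of the absolutely continuous parts of the $\nu_j$ decrease to $0$ almost everywhere. Hence almost every $y\in Y$ satisfies
\[
\lim_{r\to0}\frac{\nu_j(B(y,r))}{\vol B(y,r)}=\vartheta_j(y)\quad\text{for all }j,\qquad\vartheta_j(y)\to0 .
\]
Fix such a $y$ and let $\alpha>0$. We claim that some $x\in\bigcup K_j$ satisfies $\phi(x)=y$ and $\Psi(x)<\alpha$. Suppose not. We apply Proposition \ref{key} with $t=r^{-2}$ and let $r\to0$.

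\emph{The function $\chi$ concentrates at finitely many points.} Let $\epsilon>0$. By (\ref{k3}), there is $k$ such that the integral of $\chi^2$ on $\{|z|\geq kr\}$ is at most $\epsilon/2$. By (\ref{k3}) and the Sobolev and H\"older inequalities, its integral on $\{|z|<kr\}\setminus K_j$ is at most $C_\eta r^{-2}\nu_j(B(y,kr))^{2/n}$. We fix $j$ such that this is at most $\epsilon/2$ for small $r$.

The points of $K_j\cap\phi^{-1}(y)$ are isolated, so they form a finite set $\{x_1,\dots,x_l\}$. For small $r$, the set $K_j\cap\{|z|<kr\}$ lies within distance $k'r$ of them, with $k'$ independent of $r$. So the integral of $\chi^2$ outside the balls $B(x_i,k'r)$ is at most $\epsilon$.

\emph{Its profiles are Gaussian.} Let $F_i$, $S_i$ and $B_i$ be the values of $F$, $S$ and $B$ at $x_i$. By (\ref{k3}), along a sequence $r\to0$ the functions $u\mapsto r^{n/2}\chi(\exp_{x_i}ru)$ converge to functions $\chi_i$ on $T_{x_i}\tX$, weakly in $W^{1,2}_\loc$ and strongly in $L^2_\loc$. We have $\sum\int\chi_i^2\geq1-\epsilon$.

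In the rescaled variable $u$, we have $z/r\to F_iu$ and $S\to S_i$ in $L^2_\loc$, and $B\to B_i$ in $L^1_\loc$. We may assume that these strong convergences also hold almost everywhere. After rescaling, the right side of (\ref{k2}) becomes $C_\eta r^2$. Therefore $\nabla\chi_i=-\chi_i\,b_iu$, where $b_i=S_i^*F_i$ is symmetric and positive definite. So $\chi_i^2$ is a multiple of $e^{-\ip{b_iu}u}$, and
\[
\int(F_iu\otimes F_iu)\,\chi_i^2=\tfrac12F_ib_i^{-1}F_i^*\int\chi_i^2=\tfrac12B_i\int\chi_i^2 .
\]
It follows that
\[
\int-\tfrac12\tr(R_{F_iu}B_i)\,\chi_i^2=\tfrac14\kappa(B_i)\int\chi_i^2 .
\]

\emph{Conclusion.} The coefficient of $\chi^2$ in (\ref{k1}) is bounded below by $-C$. On the balls $B(x_i,k''r)$, with $k''\geq k'$, we use (\ref{Gamma}) and the Fatou lemma. Letting then $k''\to\infty$, we obtain
\[
0\geq\frac14\sum_i\Psi(x_i)\int\chi_i^2-C\epsilon\geq\frac\alpha4(1-\epsilon)-C\epsilon .
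\]
This is false for small $\epsilon$, which proves the claim.

By the area formula, the claim gives $\phi_*(\mathbf 1_{\{\Psi<\alpha\}}J\,dv_g)\geq dv_h$. As $J$ is bounded on $\{\Psi<1\}$, we can let $\alpha\to0$.
\end{proof}

By Lemma \ref{amgm} and the inequality $\tn F\geq nJ^{1/n}$, we have on $E$
\[
n(n-1)J^{2/n}+2\eta nJ^{1/n}\leq n(n-1)s_g+2\eta\tn{df}.
\]
Outside $X_0$ we have $s_g=1$ and $\tn{df}=n$. So $J\leq J_\eta$ on $E$, where
\[
J_\eta=(s_g+C\eta)^{n/2}\ \text{ on }X_0,\qquad J_\eta=1\ \text{ outside }X_0 .
\]
Hence
\begin{equation}\label{chain}
\phi_*(J_\eta\,dv_g)\geq\phi_*(\mathbf 1_EJ\,dv_g)\geq dv_h .
\end{equation}

\subsection{Proof of the inequality}

In the open case we must check that $\phi$ does not bring volume in from infinity. Let $\varrho$ be a proper smooth nonnegative function on $N$ with bounded gradient and Hessian, obtained by mollifying a distance function. Let $\zeta_j=\zeta_0(\varrho-j)$, where $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

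\begin{lemma}\label{flux}
In the open case, $\int(\zeta_j\circ\phi-\zeta_j)\,dv_g\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Here $\eta$ is fixed, and the implicit constants depend on it. As $d<D$, Proposition \ref{existence} gives $\int d^2<\infty$. So the integral $\epsilon_j$ of $d^2$ on a neighbourhood of fixed size of the shell $\Sigma_j=\{j\leq\varrho\leq j+1\}$ tends to $0$. For large $j$ we have $g=h$ on this neighbourhood. By the Taylor formula it is enough to prove
\[
\int\ip aw=O(\epsilon_j),\qquad a=\nabla\zeta_j .
\]
We identify $T_{\phi(x)}Y$ with $T_xY$ by the parallel transport $P$. Then $z(\phi,f)=w$, and $F$ and $S$ become endomorphisms. Let $\omega$ be a cutoff function equal to $1$ on $\Sigma_j$, supported in a unit neighbourhood of it, with bounded gradient.

Equation (\ref{EL}) with $\xi=\omega^2d^2z(\phi,f)$ gives, as in Lemma \ref{local},
\begin{equation}\label{f1}
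\int\omega^2\big(d^2\tn F+|v|d^3\big)=O(\epsilon_j).
\end{equation}
With $\xi=\omega^2z(\phi,f)$ it gives
\[
\int\omega^2(\tn F-\tr S)+2\omega\ip{S\nabla\omega}w\leq O(\epsilon_j),
\]
while (\ref{divw}) gives $\int\omega^2(\tn F-n)+2\omega\ip{\nabla\omega}w\geq0$. We subtract, and use $|S-1|^2\leq2(n-\tr S)$ and the Cauchy--Schwarz inequality. The result is
\begin{equation}\label{f2}
\int\omega^2(n-\tr S)=O(\epsilon_j).
\end{equation}

We now take $\xi=P\big(a-\frac12R(a,w)w\big)$, which is a Killing field in the variable $\phi$ up to second order. Modulo $O(d^2(1+|F|))$, for a unit vector $e$ we have
\[
\nabla_ew=Fe-e,\qquad P^{-1}\nabla_eP=\tfrac12R(w,e+Fe).
\]
With the Bianchi identity this gives, modulo the same error,
\[
P^{-1}\nabla_e\xi=\nabla_ea+R(w,e)a+R(w,a)(Fe-e).
\]
We pair this with $S$, term by term. As $S+S^*\leq2$, we have $\ip S{\nabla a}=\Delta\zeta_j+O(n-\tr S)$. The trace of $e\mapsto R(w,e)a$ is $-\Ric(w,a)=(n-1)\ip aw$. The skew endomorphism $R(w,a)$ is traceless, and orthogonal to the symmetric endomorphism $FS^*$. Finally $\ip v\xi=\eta q(d)\ip aw$. Altogether
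\[
\ip S{\nabla\xi}+\ip v\xi=\Delta\zeta_j+(n-1+\eta)\ip aw+O\big(n-\tr S+d^2(1+\tn F)+|v|d^3\big)
\]
on $\Sigma_j$, and $\xi$ vanishes elsewhere. We integrate and use (\ref{f1}) and (\ref{f2}).
\end{proof}

We integrate $\zeta_j$ against (\ref{chain}) and let $j\to\infty$. In the closed case we integrate the constant $1$. In both cases the nonnegative measure $\phi_*(J_\eta\,dv_g)-dv_h$ has total mass
\begin{equation}\label{mass}
\int_{X_0}J_\eta\,dv_g-\vol_h(N_0)=\mathcal V(g)+O(\eta).
\end{equation}
Letting $\eta\to0$ proves that $\mathcal V(g)\geq0$.

\section{Global rigidity}

\subsection{The case of equality}

Let $\mathcal O$ be the bundle of orthonormal frames of $Y$, with its natural metric. In a local orthonormal frame $(e_i)$ of $\tX$, a pair $(\phi,S)$ with $S$ orthogonal is a map $\Xi$ to $\mathcal O$. We say that $\Xi$ is $W^{1,2}$ if its compositions with Lipschitz functions are $W^{1,2}$, and its approximate differential is square integrable. The next computation is the local form of Proposition \ref{cover}.

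\begin{lemma}\label{frame}
Let $\Xi=(\phi,S)$ be a $W^{1,2}$ map from a ball of $\tX$ to $\mathcal O$. Suppose that $b=S^{-1}d\phi$ is symmetric and positive definite, and that $\Div S=0$. Then $\kappa(B)\leq-\Scal_g$ almost everywhere.
\end{lemma}

\begin{proof}
The solder and connection forms of $\mathcal O$ are bounded, and so are their differentials. So their pull-backs by $\Xi$ satisfy the structure equations in the sense of distributions.

Write the connection of $Y$, pulled back by $S$, as $\nabla+a$, with $a\in L^2$. The coefficients $a_{ijk}=\ip{a(e_i)e_j}{e_k}$ are skew in $j,k$. The condition $\Div S=0$ means $\sum_ia(e_i)e_i=0$. The curvature of $\nabla+a$ is $R_g+d^\nabla a+a\wedge a$, and it is also the pull-back of $R$. In its double trace, the term $d^\nabla a$ gives $2\Div\sum_ia(e_i)e_i=0$. What remains is
\[
-\kappa(B)=\Scal_g+\sum_{i,j,k}a_{ijk}a_{jik}.
\]
We show that the last sum is nonnegative, working at a point in an eigenbasis of $b$. The terms with $i=j$ are squares, and the other terms with a repeated index vanish. Three distinct indices, say $1,2,3$, contribute $-2\mathfrak q(x)$, where
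\[
x=(a_{123},a_{231},a_{312}),\qquad\mathfrak q(x)=x_1x_2+x_2x_3+x_3x_1 .
\]
The first structure equation is $d^\nabla b+a\wedge b=0$. As $b$ is symmetric, the totally skew part of $d^\nabla b$ vanishes. So the totally skew part of $a\wedge b$ vanishes too:
\[
(\lambda_2+\lambda_3)x_1+(\lambda_1+\lambda_3)x_2+(\lambda_1+\lambda_2)x_3=0 .
\]
This says that $x$ is $\mathfrak q$-orthogonal to $\lambda=(\lambda_1,\lambda_2,\lambda_3)$. The form $\mathfrak q$ has signature $(1,2)$ and $\mathfrak q(\lambda)>0$. Hence $\mathfrak q(x)\leq0$.
\end{proof}

The following statement ends the proof of Theorem \ref{volume}.

\begin{proposition}\label{equality}
Under the hypotheses of the second part of Theorem \ref{volume}, there is an equivariant isometry $\phi:\tX\to Y$ such that $\int_XG(\dist(\phi,f))<\infty$.
\end{proposition}

\begin{proof}
Let $(\phi_\eta,S_\eta)$ be the solutions given by Proposition \ref{existence}, for a sequence $\eta\to0$. As $\int G(d)\leq C$, the bounds of Lemma \ref{local} are uniform in $\eta$ on each ball. In particular the fields $v$ tend to $0$ in $L^1_\loc$. Moreover Lemma \ref{translation} gives $\int e_\tau\leq C\tau^2$.

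\emph{The differentials are almost isometric on large sets.} By (\ref{chain}) and (\ref{mass}), the integral of the nonnegative function $J_\eta-\mathbf 1_EJ$ tends to $0$. On $E$ we have $\kappa(B)\leq n(n-1)+C\eta$. By Lemma \ref{amgm}, the set $E'_\eta$ where $\frac23\leq B\leq2$ satisfies $\vol(X\setminus E'_\eta)\to0$.

\emph{The frames converge.} We work on a small ball of $\tX$, and take for $T_\tau$ flows which are coordinate translations on this ball. Let $\Xi_\eta=(\phi_\eta,S_\eta)$ on $E'_\eta$, extended measurably by arbitrary frames over $\phi_\eta$.

Suppose that $x$ and $T_\tau x$ are in $E'_\eta$ and that $\tau$ is small. Let $O$ be the orthogonal factor of $F_\tau$, so that $O=S_\eta\circ T_\tau+O(\tau)$. The singular values of $F_\tau$ are at least $1/2$ and $A^*S_\eta$ is a contraction. So the first term of (\ref{gain}) is
\[
\tn{F_\tau}-\ip{A^*S_\eta}{F_\tau}\geq\tfrac14|A^*S_\eta-O|^2 .
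\]
By (\ref{trU}), the second term is at least $\frac13G(|\xi_\tau|)$. Using (\ref{taylor}) to compare $A$ with the parallel transport, we get
\[
\int\min\big(\dist(\Xi_\eta,\Xi_\eta\circ T_\tau),1\big)^2\leq C\tau^2+C\vol(X\setminus E'_\eta).
\]
The integrals of $d$ on the ball are bounded. By the Riesz--Kolmogorov criterion and a diagonal argument, a subsequence of $\Xi_\eta$ converges almost everywhere on $\tX$ to an equivariant pair $\Xi=(\phi,S)$.

The limit satisfies the same inequality with right side $C\tau^2$. So its compositions with compactly supported Lipschitz functions are $W^{1,2}_\loc$, and by the Fatou lemma its approximate differential is in $L^2_\loc$. Also $\int G(\dist(\phi,f))\leq C$. A truncation then shows that $\Xi$ is locally $W^{1,2}$.

\emph{The limit solves the equation without potential.} Fix $y\in Y$ and a cutoff function $\omega\geq0$. Use (\ref{EL}) with $\xi=\omega\,z(\phi_\eta,y)$. As $\ip v{z(\phi_\eta,y)}\geq-|v|\dist(f,y)$, we obtain
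\[
-\int\ip{S_\eta\nabla\omega}{z(\phi_\eta,y)}\geq\int\omega\,\tn{d(\exp_y^{-1}\circ\,\phi_\eta)}-C\int\omega|v| .
\]
The functions $\dist(\phi_\eta,y)$ are bounded in $W^{1,1}_\loc$, hence locally equi-integrable. So the left side converges. The first integral on the right is lower semicontinuous. We pass to the limit and integrate by parts. With $z$, $U$ and $A$ evaluated at $(\phi(x),y)$, this gives
\[
\ip S{U\,d\phi}+\ip{\Div S}z\geq\tn{A^*d\phi}.
\]
For almost every $x$, this holds for a countable dense set of points $y$, hence for all $y$. Taking $y=\phi(x)$ shows that $S$ calibrates $d\phi$. By (\ref{taylor}) we then have $\ip{\Div S}z\geq-O(|z|^2)$ for all small $z$, so $\Div S=0$.

\emph{The limit is an isometry.} By (\ref{mass}) and the Fatou lemma, $\phi_*dv_g\leq dv_h$. If $\phi$ agrees with a $C^1$ map on a compact set $K\subset X$, then $\vol_g(K)\leq\vol_h(\phi(K))\leq\int_KJ$. So $J\geq1$ almost everywhere. Lemma \ref{frame} gives $\kappa(B)\leq n(n-1)$, and Lemma \ref{amgm} then gives $B=1$, that is $d\phi=S$.

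Thus $\phi$ is Lipschitz and weakly harmonic, hence smooth. It is a local isometry between complete simply connected manifolds, so it is an isometry.
\end{proof}

\subsection{Minimality of the dual volume}

We prove Theorem \ref{dual} by extending $g$ outside $M$. The extension is the one of Bartnik \cite{Bar} and Shi--Tam \cite{ST}, modified so that it agrees with $h$ near infinity.

Outside $M$, write $h=dr^2+\gamma_r$. Let $dA$, $\II$ and $H$ be the area form, second fundamental form and mean curvature of the level sets of $r$ for $h$, and put $\sigma=\frac12(H^2-|\II|^2)$. The level sets are convex and $\partial_rH=n-1-|\II|^2$. So $H$ stays between two positive constants, and $\sigma$ is nonnegative and bounded. The Gauss equation and the Einstein condition show that the scalar curvature of $u^2dr^2+\gamma_r$ is
\begin{equation}\label{scalu}
-n(n-1)+2u^{-3}\big(H\partial_ru-u^2\Delta_{\gamma_r}u+(n-1+\sigma)u(u^2-1)\big).
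\end{equation}

Let $\theta(r)=\zeta_0(r-j)$ with $j$ large. We take $u=1+\theta\beta$, where $\beta$ solves
\[
H\partial_r\beta=u^2\Delta_{\gamma_r}\beta-(n-1+\sigma)u(u+1)\beta,\qquad\beta|_{r=0}=H_h/H_g-1>-1 .
\]
By the maximum principle, $u$ stays between two positive constants and $\sup|\beta|$ decays exponentially in $r$, uniformly in $j$. By the Krylov--Safonov and Schauder estimates, the solution exists for all $r$ and is smooth. The scalar curvature (\ref{scalu}) is equal to $-n(n-1)+2H\theta'\beta/u^3$.

Put $\mu=H\beta/u$. As $\partial_r(H\,dA)=(2\sigma+n-1)\,dA$, we find
\begin{equation}\label{mu}
\partial_r(\mu\,dA)=\Big(\Delta_{\gamma_r}\beta-(n-1)\beta-\frac{\sigma\theta\beta^2}u-\frac{H\theta'\beta^2}{u^2}\Big)dA .
\end{equation}
We multiply by the sign of $\beta$ and use the Kato inequality. For large $r$ the quadratic terms are absorbed by the linear one. So $\int|\beta|\,dA$ tends to $0$ as $r\to\infty$, uniformly in $j$. Next we integrate (\ref{mu}) on $0\leq r\leq j$, where $\theta=1$. At $r=0$ we have $\mu=H_h-H_g$, hence
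\begin{equation}\label{collar}
(n-1)\int_0^j\!\!\int(u-1)\,dA\,dr\leq\int_{\partial M}(H_h-H_g)+o(1)\qquad(j\to\infty).
\end{equation}

We glue $(M,g)$ to $u^2dr^2+\gamma_r$. This gives a metric on $N$ which is equal to $h$ for $r\geq j+1$. Along $\partial M$, the induced metrics and the mean curvatures of the two sides agree. By Miao's smoothing \cite[Section 3]{Mia}, such a metric is a uniform limit of smooth metrics which agree with it outside shrinking neighbourhoods of $\partial M$, and whose scalar curvatures are uniformly bounded below. Applying Theorem \ref{volume} to them gives
\[
0\leq\int_Ms_g^{n/2}\,dv_g-\vol_h(M)+\int_0^j\!\!\int(u-1)\,dA\,dr+C\int_j^{j+1}\!\!\int|\beta|\,dA\,dr .
\]
Together with (\ref{collar}), this proves Theorem \ref{dual} when $j\to\infty$.

\subsection{Proof of Theorem \ref{main}}

Let $(N_i,h_i)$ be the complete manifold which contains $M_i$, and let $f:M_1\to M_2$ be the given map.

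\paragraph{Closed manifolds.}

We may assume that $f$ is smooth. Theorem \ref{volume}, applied to $f$ and to a homotopy inverse, shows that $M_1$ and $M_2$ have the same volume. By the case of equality, $f$ is homotopic to an isometry.

\paragraph{The second fundamental forms agree.}

Suppose now that the boundaries are not empty. We identify $M_1$ with $M_2$ by $f$, and denote by $\gamma$ the common boundary metric. Theorem \ref{dual}, applied in both directions, gives $V^*(h_1)=V^*(h_2)$.

The functional $V^*$ is differentiable at an Einstein metric. There it has the same first variation as the Einstein--Hilbert action
\[
-\frac1{2(n-1)}\Big(\int_M\big(\Scal+(n-1)(n-2)\big)+2\int_{\partial M}H\Big).
\]
The classical formula for this variation gives
\[
\dot V^*=-\frac1{2(n-1)}\int_{\partial M}[\II,\dot\gamma],\qquad\text{where }[\alpha,\alpha']=\tr\alpha\,\tr\alpha'-\ip\alpha{\alpha'} .
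\]

Move $\partial M_2$ inside $N_2$ with an arbitrary smooth normal speed $\psi$. For small times we get convex domains, whose boundary metrics $\gamma_\tau$ satisfy $\dot\gamma=2\psi\,\II_2$. Extend $\gamma_\tau$ to a smooth family of metrics on $M_1$ starting at $h_1$. By Theorem \ref{dual}, the difference of the two dual volumes is nonnegative, and it vanishes at $\tau=0$. So its derivative vanishes, for every $\psi$. This means that $[\II_1,\II_2]=[\II_2,\II_2]$ at each point. Exchanging the roles, we also get $[\II_1,\II_2]=[\II_1,\II_1]$.

We finish as in Herglotz's proof of the rigidity of ovaloids \cite{Her}. The form $[\cdot,\cdot]$ is non-degenerate with exactly one positive direction, and $[\II_2,\II_2]>0$. The tensor $\II_1-\II_2$ is isotropic and orthogonal to $\II_2$. So it is zero. In particular $H_1=H_2$, and therefore $\vol(M_1)=\vol(M_2)$.

\paragraph{Construction of the isometry.}

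Glue $M_1$ to $N_2\setminus M_2$ along the boundary. In Fermi coordinates, the Einstein equation determines all the normal derivatives of the metric from $\gamma$ and $\II$. So the result is a smooth Einstein metric $g$. After an isotopy of $f$ relative to the boundary, which matches the Fermi coordinates, we view $g$ as a metric on $N_2$, equal to $h_2$ outside $M_2$. It satisfies $\mathcal V(g)=0$. Proposition \ref{equality} gives an equivariant isometry $\phi:(Y,g)\to(Y,h_2)$ whose displacement $d$ satisfies $\int G(d)<\infty$.

It remains to see that $\phi$ is the identity on each component $\Omega$ of the preimage of $N_2\setminus M_2$. Einstein metrics are real analytic \cite{DK}. So $\phi|_\Omega$, which is an isometry between connected open subsets of $(Y,h_2)$, extends to an isometry $I$ of $Y$ \cite[Ch. VI, Cor. 6.4]{KN}.

The area element increases along the normal rays of $\Omega$, so $G(d)$ is integrable along almost every such ray. The displacement of $I$ is convex, hence it is bounded along these rays. So $I$ fixes their endpoints, and by continuity it fixes a non-empty open subset of the sphere at infinity. As $Y$ is negatively curved, an isometry which fixes three points at infinity fixes a point $o\in Y$, namely the projection of one of them on the geodesic joining the other two. The differential of $I$ at $o$ then fixes an open set of directions, so $I$ is the identity.

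Thus $\phi$ induces an isometry from $M_1$ to $M_2$ which is equal to $f$ on the boundary. As $M_2$ is convex, the geodesic homotopy from $f$ to $\phi$ stays in $M_2$, and it fixes the boundary. This ends the proof of Theorem \ref{main}.

\begin{thebibliography}{DKM23}

\bibitem[Ale05]{Ale} A.~D. Alexandrov. \emph{Convex polyhedra}. Springer, 2005.

\bibitem[AST07]{AST} I. Agol, P. Storm, and W. Thurston. Lower bounds on volumes of hyperbolic Haken 3-manifolds. \emph{J. Amer. Math. Soc.}, 20:1053--1077, 2007.

\bibitem[Bar93]{Bar} R. Bartnik. Quasi-spherical metrics and prescribed scalar curvature. \emph{J. Differential Geom.}, 37:31--71, 1993.

\bibitem[BC14]{BC} S. Brendle and O. Chodosh. A volume comparison theorem for asymptotically hyperbolic manifolds. \emph{Comm. Math. Phys.}, 332:839--846, 2014.

\bibitem[BCG95]{BCG} G. Besson, G. Courtois, and S. Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.}, 5:731--799, 1995.

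\bibitem[BMS23]{BMS} F. Bonsante, G. Mondello, and J.-M. Schlenker. Minimizing immersions of a hyperbolic surface in a hyperbolic 3-manifold. \emph{Amer. J. Math.}, 145, 2023.

\bibitem[Cal78]{Cal} C. Callias. Axial anomalies and index theorems on open spaces. \emph{Comm. Math. Phys.}, 62:213--234, 1978.

\bibitem[DK81]{DK} D. DeTurck and J. Kazdan. Some regularity theorems in Riemannian geometry. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 14:249--260, 1981.

\bibitem[DKM23]{DKM} M. Dahl, K. Kr\"oncke, and S. McCormick. A volume-renormalized mass for asymptotically hyperbolic manifolds. arXiv:2307.06196.

\bibitem[DS26]{DS} B. Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core. arXiv:2612.00396.

\bibitem[EG92]{EG} L.~C. Evans and R.~F. Gariepy. \emph{Measure theory and fine properties of functions}. CRC Press, 1992.

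\bibitem[Fil07]{Fil} F. Fillastre. Polyhedral realisation of hyperbolic metrics with conical singularities on compact surfaces. \emph{Ann. Inst. Fourier}, 57:163--195, 2007.

\bibitem[FP20]{FP} J. Fine and B. Premoselli. Examples of compact Einstein four-manifolds with negative curvature. \emph{J. Amer. Math. Soc.}, 33:991--1038, 2020.

\bibitem[GL83]{GL} M. Gromov and H.~B. Lawson. Positive scalar curvature and the Dirac operator on complete Riemannian manifolds. \emph{Publ. Math. IH\'ES}, 58:83--196, 1983.

\bibitem[GL91]{GrL} C.~R. Graham and J.~M. Lee. Einstein metrics with prescribed conformal infinity on the ball. \emph{Adv. Math.}, 87:186--225, 1991.

\bibitem[Her43]{Her} G. Herglotz. \"Uber die Starrheit der Eifl\"achen. \emph{Abh. Math. Sem. Univ. Hamburg}, 15:127--129, 1943.

\bibitem[HJ24]{HJ} U. Hamenst\"adt and F. J\"ackel. Negatively curved Einstein metrics on Gromov--Thurston manifolds. Preprint, 2024.

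\bibitem[KN63]{KN} S. Kobayashi and K. Nomizu. \emph{Foundations of differential geometry, Vol. I}. Interscience, 1963.

\bibitem[Koi78]{Koi} N. Koiso. Non-deformability of Einstein metrics. \emph{Osaka J. Math.}, 15:419--433, 1978.

\bibitem[Lab92]{Lab} F. Labourie. M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension 3. \emph{J. Differential Geom.}, 35:609--626, 1992.

\bibitem[LeB95]{LeB} C. LeBrun. Einstein metrics and Mostow rigidity. \emph{Math. Res. Lett.}, 2:1--8, 1995.

\bibitem[Mia02]{Mia} P. Miao. Positive mass theorem on manifolds admitting corners along a hypersurface. \emph{Adv. Theor. Math. Phys.}, 6:1163--1182, 2002.

\bibitem[Mos73]{Mos} G.~D. Mostow. \emph{Strong rigidity of locally symmetric spaces}. Princeton University Press, 1973.

\bibitem[Ope26]{OAI} OpenAI. An integral scalar curvature bound for real simplicial volume. Preprint, github.com/openai/math, 2026.

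\bibitem[Pog73]{Pog} A.~V. Pogorelov. \emph{Extrinsic geometry of convex surfaces}. American Mathematical Society, 1973.

\bibitem[Pro22]{Pro} R. Prosanov. Hyperbolic 3-manifolds with boundary of polyhedral type. arXiv:2210.17271.

\bibitem[SCV26]{Ren} \emph{Scalar curvature, volume comparison and renormalised volume}. Preprint, arXiv:2612.12750.

\bibitem[Sch06]{Sch06} J.-M. Schlenker. Hyperbolic manifolds with convex boundary. \emph{Invent. Math.}, 163:109--169, 2006.

\bibitem[Sch89]{Sco} R. Schoen. Variational theory for the total scalar curvature functional for Riemannian metrics and related topics. In \emph{Topics in calculus of variations}, Lecture Notes in Math. 1365, pages 120--154. Springer, 1989.

\bibitem[ST02]{ST} Y. Shi and L.-F. Tam. Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature. \emph{J. Differential Geom.}, 62:79--125, 2002.

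\bibitem[TV95]{TV} S. Trapani and G. Valli. One-harmonic maps on Riemann surfaces. \emph{Comm. Anal. Geom.}, 3:645--681, 1995.

\bibitem[Wit82]{Wit} E. Witten. Supersymmetry and Morse theory. \emph{J. Differential Geom.}, 17:661--692, 1982.

\bibitem[Zha01]{Zha} W. Zhang. \emph{Lectures on Chern--Weil theory and Witten deformations}. World Scientific, 2001.

\end{thebibliography}

\end{document}
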